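# Local sparse spanning graphs with an optimal number of probes

Claude

*Autonomous unpublished manuscript*

**Abstract.** A local sparse spanning graph algorithm decides, one edge at a time and consistently, membership in a connected spanning subgraph with at most $(1+\varepsilon)n$ edges. For bounded-degree graphs the known probe bounds were $\Omega(\sqrt n)$ and $\tilde O(n^{2/3})$. We show that the answer is $\Theta(\sqrt n)$, and we attain it with optimal stretch $O(\log n)$. With $\tilde O(\sqrt n)$ probes, the subgraph can be made to contain the exact minimum spanning tree for arbitrary weights. For graphs with $m$ edges and no degree bound, the answer is $\tilde\Theta(\sqrt m)$.

## 1. The problem and the results

Let $G=(V,E)$ be a simple graph on $V=[n]$. A *probe* returns the degree of a vertex, or its $i$-th neighbour together with the edge weight, if any. A local computation algorithm receives an edge, makes probes, and keeps or discards the edge. Different queries share only a random tape, so the set $K$ of kept edges is determined by $G$ and the tape.

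Following Levi, Ron and Rubinfeld [LRR], we call it a *local sparse spanning graph (LSSG) algorithm* if, for every connected $G$:

- $(V,K)$ is always connected;
- $|K|\le(1+\varepsilon)n$ with probability at least $1-1/n$.

We count worst-case probes per query and do not optimise the length of the tape. Throughout, $0<\varepsilon\le1$, $2\le d\le n$, and $\tilde O$ hides powers of $\log n$.

### Previous results

**Bounded degree.** Levi, Ron and Rubinfeld proved in 2014 that $\Omega(\sqrt n)$ probes are necessary for constant degree and constant $\varepsilon$. They left the complexity for general bounded-degree graphs open. The best upper bound, due to Lenzen and Levi [LL], is $\tilde O(n^{2/3})\,\mathrm{poly}(d/\varepsilon)$ for maximum degree $d$, with stretch $O(\log n\,(d+\log n)/\varepsilon)$.

Bounds near $\sqrt n$ were known for expanders and well-clusterable graphs [LRR, LMT]. Peng and Wang [PW] obtained an exact spanning tree of a bounded-degree expander with $\tilde O(\sqrt n)$ probes.

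**Weighted graphs.** Levi, Medina and Prigan [LMP] recently obtained a connected spanning subgraph of weight at most $1+\varepsilon$ times that of the minimum spanning tree (MST), in general bounded-degree graphs. Their probe bound, as a function of $n$, is $\tilde O(n^{2/3})$.

**Unbounded degree.** Bodwin and Fleischmann [BF] gave an $\tilde O(n/\varepsilon)$ bound for all graphs. Rubinfeld [R, Problem 1] asked whether $o(n)$ is possible for all graphs with $O(n)$ edges. This question is left open in [BF].

### New results

**Theorem 1.** For graphs of maximum degree at most $d$, there is an LSSG algorithm making $\sqrt n\cdot\mathrm{poly}(d/\varepsilon)$ probes. The endpoints of every discarded edge are joined in $K$ by a path of length at most $\log n\cdot\mathrm{poly}(d/\varepsilon)$.

There is no logarithmic factor in the probe bound, so it matches the lower bound of [LRR]. The stretch is also optimal in $n$ for $\varepsilon<1/2$, since there are cubic graphs of girth $\Omega(\log n)$.

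**Theorem 2.** For graphs of maximum degree at most $d$ with arbitrary edge weights, there is an LSSG algorithm making $\tilde O(\sqrt n)\,\mathrm{poly}(d/\varepsilon)$ probes whose output always contains the MST (ties broken by vertex labels). For weights in $[1,W]$, it gives a $(1+\varepsilon)$-approximate minimum-weight spanning subgraph with $\tilde O(\sqrt n)\,\mathrm{poly}(dW/\varepsilon)$ probes.

**Theorem 3.** For graphs of *average* degree at most $d$, there is an LSSG algorithm making $\tilde O(\sqrt{dn})\,\mathrm{poly}(1/\varepsilon)$ probes.

This answers Rubinfeld's question. The next theorem shows that the bound is optimal at every density, up to logarithmic factors.

**Theorem 4.** Let $b\ge81$, $N\ge3$, $d=b+79$ and $n=2bN$. Suppose an algorithm outputs, on every connected $d$-regular $n$-vertex graph, a connected spanning subgraph with at most $2n$ edges with probability at least $2/3$. Then it needs $\Omega(\sqrt{dn})$ degree and neighbour probes.

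### The idea and related work

Peng and Wang, building on [LMT], certify connectivity by a birthday argument. About $\sqrt n$ random walks form a core, and a second exploration of about the same size must hit it. Their proof needs the walks to mix, and hence needs expansion.

Our test also uses a birthday argument, with a separate core for each queried edge. The core is grown from one endpoint and hit from the other, using only edges whose endpoints are guaranteed to stay connected. Mixing is then unnecessary: it suffices that the two walk distributions *overlap*. An entropy argument shows that, in every graph, they overlap for all but $\varepsilon n$ edges.

Several ingredients come from earlier work.

- Collision tests go back to Goldreich and Ron [GR1]. Fei and Rubinfeld [FR] recently gave a sharper analysis of their bipartiteness test.
- Entropy is used to compare walks from adjacent vertices in [BDKY], and as a potential for repeated averaging in [AL].
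- Lemma 8 is in the spirit of the Karger–Klein–Tarjan sampling lemma [KKT]. Its proof combines an Occam's razor union bound with correlated sampling [KT].
- Computing most of the MST locally and cutting it into pieces are also the first steps of [LMP].

**Conventions.** The letter $C$ denotes a sufficiently large absolute constant, not always the same one. Total variation distance is written TV. "With high probability" means with probability $1-O(n^{-2})$.

If $n$ is below a suitable fixed polynomial in $d/\varepsilon$ (in $2/\varepsilon$ for Theorem 3), we read the whole graph and output its minimum spanning forest. We may therefore assume that each polynomial in these parameters and $\log n$ appearing below is at most $n^{0.01}$.

## 2. Two simple tools

**Lemma 5 (birthday bound).** Let $\nu$ be a measure of mass $\beta>0$ on a set $\Omega$ of size $s$. Let $\mu,\mu'\ge\nu$ be probability distributions, possibly on a larger set. Take $\lceil C\beta^{-1}\sqrt s\ln n\rceil$ independent samples from each. With probability at least $1-n^{-5}$, the two samples share a point of $\Omega$.

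*Proof.* Each sample can be generated so that with probability $\beta$ it is drawn from $\nu/\beta$. Put $r=\lceil2\sqrt s\rceil$. With probability at least $0.9$, a batch of $\lceil8r/\beta\rceil$ samples per side contains $r$ such draws on each side.

The probability that these $2r$ i.i.d. draws are distinct is largest for the uniform law, so it is at most $e^{-r(2r-1)/s}\le e^{-4}$. Given a repetition, exchangeability shows that there is one across the two sides with probability at least $1/2$. So a batch succeeds with probability at least $1/3$. Use $O(\log n)$ batches. ∎

Fix a total order on the edges, and let $G_{<e}$ consist of the edges preceding $e$. Define $F_k$ as follows. An edge $e$ belongs to $F_k$ if one of its endpoints lies in a component of $G_{<e}$ that has fewer than $k$ vertices and does not contain the other endpoint.

**Lemma 6.** The set $F_k$ is contained in the minimum spanning forest. It spans each component of $G$ with fewer than $k$ vertices, and it has at most $n/k$ trees in the other components together. If the maximum degree is at most $d$, membership in $F_k$ can be decided with $O(kd)$ probes.

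*Proof.* Run Kruskal's algorithm, and call a component *large* if it has at least $k$ vertices. Then $F_k$ consists of all selected edges except those that merge two large components.

A large component is created from two small ones at most $n/k$ times. So the number of omitted edges plus the final number of large components is at most $n/k$. This sum is the number of trees in question. Two searches, each stopped at $k$ vertices, decide membership. ∎

## 3. Proof of Theorem 2

We start here because this is the shortest route to the exponent $1/2$. Order the edges by weight and put $k=\lceil28\varepsilon^{-1}\ln n\rceil$.

### Small pieces

Call an edge of $F_k$ *thick* if both of its sides in its tree have at least $k$ vertices. The thick edges of a tree form a subtree.

Deleting all thick edges would leave components of size at most $dk$. Indeed, each such component consists of one vertex and at most $d$ branches of size less than $k$. That vertex is a vertex of the thick subtree, or a centroid if the tree has no thick edge.

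The component at a leaf of a thick subtree has at least $k$ vertices, so there are at most $n/k$ such leaves. Hence at most $3n/k$ thick edges touch a vertex of thick degree at least three. Delete these edges, and delete every other thick edge independently with probability $1/k$. Call the resulting forest $F'$, and call its trees *pieces*.

With high probability, there are $N\le6n/k$ pieces and the surviving thick edges form paths of length $O(k\log n)$. Each piece then has $O(dk^2\log n)$ vertices. It can be explored, with all its incident edges, using $\mathrm{poly}(dk)$ probes.

Keep $F'$, and discard every other edge inside a piece. Contract the pieces to obtain a loopless multigraph $G^*$. Since $F'\subseteq \mathrm{MST}(G)$, we have
$$\mathrm{MST}(G)=F'\cup\mathrm{MST}(G^*).$$

### Descending walks

A *state* is a pair $(X,i)$, where $X$ is a node of $G^*$ and $0\le i\le\deg X$. Suppose $e=XY$ is the $i$-th lightest edge at $X$ and the $j$-th lightest at $Y$. Its *upper states* are $(X,i)$ and $(Y,j)$. Its *lower states* are $(X,i-1)$ and $(Y,j-1)$.

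A descending walk stops at any state $(X,0)$. At an upper state of $e$, it stops with probability $\alpha=1/(dk)$, and otherwise moves to a uniformly random lower state of $e$. Let $\pi_s$ be the law of the node at which a walk from state $s$ stops.

**Algorithm.** To decide an edge $e$ of $G^*$, run $\lceil C\sqrt n\ln n\rceil$ descending walks from each of its two lower states. Discard $e$ if walks from the two sides stop at a common node, and keep it otherwise.

These walks use only edges lighter than $e$. A discarded edge is therefore the heaviest edge of a cycle in $G^*$, so $K\supseteq\mathrm{MST}(G)$ always.

With high probability, all walks for all queries have length $O(\alpha^{-1}\log n)$, which gives the stated probe bound. A query that would exceed this bound stops and keeps its edge.

### Few edges are kept

Write Ent for Shannon entropy in nats. Let $e$ have lower states $a,b$ and upper states $a',b'$, and put $\bar\pi=(\pi_a+\pi_b)/2$.

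Each of $\pi_{a'},\pi_{b'}$ is a mixture of $\bar\pi$, with weight $1-\alpha$, and a point mass. By concavity, each has entropy at least $\mathrm{Ent}(\bar\pi)-\alpha\ln n$. Pinsker's inequality gives
$$2\,\mathrm{Ent}(\bar\pi)-\mathrm{Ent}(\pi_a)-\mathrm{Ent}(\pi_b)=\mathrm{KL}(\pi_a\|\bar\pi)+\mathrm{KL}(\pi_b\|\bar\pi)\ge \mathrm{TV}(\pi_a,\pi_b)^2 .$$
Therefore
$$\mathrm{TV}(\pi_a,\pi_b)^2\le \mathrm{Ent}(\pi_{a'})+\mathrm{Ent}(\pi_{b'})-\mathrm{Ent}(\pi_a)-\mathrm{Ent}(\pi_b)+2\alpha\ln n .$$

Sum over $e$. At each node $X$, the entropies telescope to $\mathrm{Ent}(\pi_{(X,\deg X)})\le\ln n$. Thus
$$\sum_e \mathrm{TV}(\pi_a,\pi_b)^2\le(N+\alpha dn)\ln n\le \frac{7n\ln n}{k}\le\frac{\varepsilon n}{4}.$$

So at most $\varepsilon n$ edges have $\mathrm{TV}(\pi_a,\pi_b)>1/2$. By Lemma 5 with $\nu=\min(\pi_a,\pi_b)$, all other edges of $G^*$ are discarded with high probability. Hence $|K|\le n-1+\varepsilon n$.

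For weights in $[1,W]$, run the algorithm with $\varepsilon/(2W)$. The kept edges outside the MST then weigh at most $\varepsilon n/2$, which is at most $\varepsilon$ times the MST weight. ∎

## 4. Walks in a sampled subgraph

This section proves the overlap statement used for Theorems 1 and 3.

Let $H\subseteq E$. An *$H$-walk* at $x$ chooses a uniformly random edge of $G$ at $x$. It crosses that edge if the edge lies in $H$, and stays at $x$ otherwise.

Given weights $\kappa_x>0$, put $w_x=\kappa_x+\deg_G x$ and $\kappa(V)=\sum_x\kappa_x$. The *killed* walk dies before each step from $x$ with probability $\kappa_x/w_x$. Let $Q$ be its substochastic transition matrix and let $L$ be the Laplacian of $H$. Then
$$M:=L+\mathrm{diag}(\kappa)=\mathrm{diag}(w)(I-Q)$$
is symmetric and positive definite. Put $\Gamma=M^{-1}$. A killed walk from $x$ makes $\Gamma(x,y)w_y$ visits to $y$ in expectation, and dies at $y$ with probability $\Gamma(x,y)\kappa_y$.

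For $A\subseteq V$, let $q_A(x)$ be the probability that the killed walk from $x$ visits $A$, counting time zero. Put $e_A=Mq_A$. This function vanishes outside $A$, and for $x\in A$,
$$e_A(x)=w_x\Pr\nolimits_x[\text{no visit to $A$ at a positive time}].\tag{1}$$
The *capacity* of $A$ is
$$\mathrm{cap}(A):=\sum_xe_A(x)=\langle q_A,Mq_A\rangle=\sum_x\kappa_xq_A(x).$$
The last expression shows that capacity is monotone, subadditive and at most $\kappa(V)$. By (1), $\mathrm{cap}(\{x\})\le w_x$.

Fix sets $V=A_0\supseteq A_1\supseteq\dots\supseteq A_J$. The *class* of $x$ is the largest $j$ with $x\in A_j$. The *outcome* of a killed walk is the last vertex it visits in the highest class it visits. Let $\mu_u$ be the law of the outcome of a walk from $u$. When $J=0$, the outcome is simply the place of death.

**Lemma 7.** $\displaystyle\sum_{uv\in H}\mathrm{TV}(\mu_u,\mu_v)^2\le(J+1)\,\kappa(V)\ln(n+1)$.

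*Proof.* Fix a vertex $x$ of class $j$, and put $f(u)=\mu_u(x)$.

If a walk from $u\ne x$ has outcome $x$, then so does its continuation from time one. Thus $f(u)\le(Qf)(u)$, that is, $(Mf)(u)\le0$.

If a walk from $x$ has outcome $x$, then either its continuation has outcome $x$, or it does not visit $A_j$ at a positive time. By (1), $(Mf)(x)\le e_{A_j}(x)$.

Put $g=\ln(1+nf)$, so that $0\le g\le\ln(n+1)$. Since $Lf\le Mf$ pointwise,
$$\sum_{uv\in H}(f(u)-f(v))(g(u)-g(v))=\langle Lf,g\rangle\le e_{A_j}(x)\ln(n+1).$$
By the mean value theorem, the term for $uv$ is at least
$$\frac{(\mu_u(x)-\mu_v(x))^2}{\mu_u(x)+\mu_v(x)+2/n}.$$

Now sum over $x$. For a fixed edge the denominators sum to $4$, so by Cauchy–Schwarz that edge contributes at least $\mathrm{TV}(\mu_u,\mu_v)^2$. The right sides sum to at most $\ln(n+1)\sum_j\mathrm{cap}(A_j)$. ∎

Lemma 7 concerns edges of $H$, but we want to discard edges outside $H$. The next lemma makes this transfer. It holds for all families of distributions at once, so the family may depend on the sample.

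**Lemma 8.** Let $k\ge2$ be an integer. Let $F$ be a forest with at most $n$ vertices and at most $n/k$ trees, and let $E'$ be a set of at most $dn$ edges on its vertices. Let $S$ contain each edge of $E'$ independently with probability $p$. With probability at least $1-e^{-n/k}$, the following holds for every family $(\mu_v)$ of distributions on a finite set:

> If at most $n/k$ edges $uv\in F\cup S$ have $\mathrm{TV}(\mu_u,\mu_v)>1/(64k)$, then at most $Cn\ln(dk)/(kp)$ edges $uv\in E'$ have $\mathrm{TV}(\mu_u,\mu_v)>1/2$.

*Proof.* Root the trees. For the least frequent residue modulo $k$, delete the edges whose lower endpoint has depth in that residue class. This gives a forest $F_0$ with at most $2n/k$ trees, each of depth less than $k$. Put $b=\lceil128\ln(dk)\rceil$.

*A union bound.* A *code* consists of a set $X$ of at most $n/k$ edges of $F_0$, together with a $b$-bit string for each component of $F_0-X$. Each vertex inherits the string of its component. The code defines the set $B$ of edges of $E'$ whose endpoints have strings differing in more than $b/8$ positions.

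There are at most $(ek)^{n/k}2^{3bn/k}\le e^{4bn/k}$ codes. For a fixed code with $|B|\ge40bn/(kp)$, the Chernoff bound gives $\Pr[|B\cap S|\le2n/k]\le e^{-5bn/k}$. So, with probability at least $1-e^{-n/k}$, every code satisfies
$$|B\cap S|\le2n/k\quad\Longrightarrow\quad|B|<40bn/(kp).\tag{2}$$

*Encoding a family.* Fix such an $S$ and a family satisfying the hypothesis. Call an edge *short* if its TV distance is at most $1/(64k)$, and *long* if it exceeds $1/2$. Let $X$ be the set of edges of $F_0$ that are not short. Represent each component of $F_0-X$ by its top vertex. By the triangle inequality, the representatives of the endpoints of a short edge are at TV distance at most $1/32$. For a long edge they are at distance at least $15/32$.

Let $\Omega$ be the underlying finite set. Draw i.i.d. uniform points $(x_i,t_i)\in\Omega\times[0,1]$, and let $c(v)=x_i$ for the first $i$ with $t_i<\mu_v(x_i)$. Then $c(v)$ has law $\mu_v$. If $\tau=\mathrm{TV}(\mu_u,\mu_v)$, then $u$ and $v$ choose the same index with probability $(1-\tau)/(1+\tau)$. Together with the coupling inequality, this gives
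$$\tau\le\Pr[c(u)\ne c(v)]\le2\tau .$$
Apply a uniformly random map $\Omega\to\{0,1\}$ to $c(v)$. The resulting bits of $u$ and $v$ differ with probability in $[\tau/2,\tau]$.

Repeat this independently $b$ times, and give each component the string of its representative. By Hoeffding's inequality, a short edge lies in $B$ with probability at most $e^{-b/128}\le1/(dk)$. The same bound holds for a long edge to lie outside $B$. So some code makes at most $n/k$ such errors on $E'$.

For this code, $|B\cap S|\le2n/k$. By (2), there are at most $40bn/(kp)+n/k$ long edges. ∎

**Corollary 9.** In the setting of Lemma 8, suppose $F\cup S\subseteq H\subseteq E$ and
$$(J+1)\,\kappa(V)\ln(n+1)\le n/(2^{12}k^3).$$
With probability at least $1-e^{-n/k}$, the outcome laws of the killed $H$-walk satisfy $\mathrm{TV}(\mu_u,\mu_v)\le1/2$ for all but $Cn\ln(dk)/(kp)$ edges $uv\in E'$.

*Proof.* By Lemma 7, at most $n/k$ edges of $H$ have TV distance above $1/(64k)$. Apply Lemma 8. ∎

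## 5. Proof of Theorem 1

We allow $G$ to have any number $c$ of components. We show that $K$ always has the same components, and that $|K|\le n-c+\varepsilon n$ with high probability.

Set
$$p=\frac{\varepsilon}{4d},\quad \delta=\frac{\varepsilon}{16d},\quad k=\lceil C(d/\varepsilon)^3\rceil,\quad \kappa=\frac1{2^{12}k^3\ln(n+1)},\quad T=\Big\lceil\frac{4d}{\kappa\delta}\Big\rceil .$$
Thus $T\le\ln n\cdot\mathrm{poly}(d/\varepsilon)$. Put $R=\lceil D\sqrt n/\ln n\rceil$, where $D$ is a sufficiently large polynomial in $d/\varepsilon$. Let $S$ contain each edge independently with probability $p$, and let $H=F_k\cup S$.

**Algorithm, on query $uv$.**

1. If $uv\in H$, keep it.
2. Otherwise, if its component in $G$ has fewer than $k$ vertices, discard it.
3. Otherwise, run $R$ unkilled $H$-walks of $2T$ steps from each of $u$ and $v$. Discard $uv$ if a walk from $u$ and a walk from $v$ share a vertex, and keep it otherwise.

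Different edges use independent parts of the tape in step 3.

The endpoints of a discarded edge are joined in $H\subseteq K$ by a path of length at most $\max(k,4T)$. The number of probes is $O(RTkd)=\sqrt n\cdot\mathrm{poly}(d/\varepsilon)$. It remains to bound $|K|$.

For the analysis, use killed walks with $\kappa_x=\kappa$ and $J=0$. Then $w_x\le2d$, and $\mu_x(y)=\kappa\Gamma(x,y)$ is symmetric in $x$ and $y$. Also,
$$\Pr[\text{a killed walk makes more than $T$ steps}]\le e^{-2/\delta}\le\delta/64.\tag{3}$$

Call a pair $(x,y)$ *light* if $\mu_x(y)\le n^{-1/2}$. Call $x$ *spread* if $\mu_x\{y:(x,y)\text{ is light}\}\ge\delta$.

For a distribution $\sigma$ on $V$, a *$\sigma$-trace* is the set of vertices visited at times $0,\dots,T$ by a killed walk started from $\sigma$. The next lemma uses intersections anywhere along the walks. This is what removes the last logarithm.

**Lemma 10.** Let $\sigma$ be supported on spread vertices, and let $r=\lfloor R/20\rfloor$. Take two families of $r$ $\sigma$-traces, all independent. With probability at least $1-\delta/2$, a trace of the first family meets a trace of the second.

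*Proof.* Put $a=\ln^2n/(72T)$, so that $a\ge\ln n/\mathrm{poly}(d/\varepsilon)$.

**Step 1: a trace $P$ has $\mathrm{cap}(P)\ge a$ with probability at least $\delta/2$.**

Let $x$ be the starting vertex. Since $x$ is spread, (3) shows that with probability at least $\delta/2$ the walk dies within $T$ steps at a vertex $y$ with $(x,y)$ light. Suppose this happens.

Work in the $H$-component of $x$, where $h=\Gamma(x,\cdot)$ is positive and $Mh\ge0$. We have $h(x)\ge1/(2d)$ and $h(y)\le n^{-1/2}/\kappa$, so $h(x)/h(y)\ge n^{1/3}$.

We use the standard ground-state proof of Hardy's inequality (see [KPP]). Put $\phi=\sqrt h$. For every real function $f$, the AM–GM inequality gives
$$(f(z)-f(z'))^2\ge\Big(\frac{f(z)^2}{\phi(z)}-\frac{f(z')^2}{\phi(z')}\Big)(\phi(z)-\phi(z')).$$
Summing over edges yields $\langle f,Mf\rangle\ge\sum_zf(z)^2(M\phi)(z)/\phi(z)$. Direct expansion gives
$$\frac{(M\phi)(z)}{\phi(z)}=\frac\kappa2+\frac{(Mh)(z)}{2h(z)}+\frac12\sum_{z':zz'\in H}\Big(\frac{\phi(z')}{\phi(z)}-1\Big)^2 .$$
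All terms are nonnegative. Taking $f=q_P$, we obtain
$$\mathrm{cap}(P)\ge\frac12\sum_{z\in P}\ \sum_{z':zz'\in H}\Big(\frac{\phi(z')}{\phi(z)}-1\Big)^2 .$$

The set $P$ contains a simple $H$-path from $x$ to $y$ with at most $T$ edges. For each edge of this path, retain the term in which $z$ is the endpoint with smaller $\phi$. That term is at least $(\ln\phi(z')-\ln\phi(z))^2$. Along the path, $\ln\phi$ drops by at least $\frac16\ln n$. Cauchy–Schwarz now gives $\mathrm{cap}(P)\ge a$.

**Step 2: restrict to vertices that are visited often enough.**

Let $w_zg(z)$ be the expected number of visits to $z$ at times $0,\dots,T$ by the killed walk from $\sigma$. Put
$$\lambda=\frac{\delta a}{64d^2},\qquad Y=\{z:g(z)\ge\lambda/n\}.$$
By subadditivity,
$$\mathbb E\,\mathrm{cap}(P\setminus Y)\le\sum_{z\notin Y}w_z^2g(z)\le4d^2\lambda=\delta a/16.$$
Markov's inequality and Step 1 give
$$\Pr[\mathrm{cap}(P\cap Y)\ge a/2]\ge3\delta/8.\tag{4}$$

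Let $\theta(U)$ be the probability that a $\sigma$-trace meets $U$. It is at least the probability that the killed walk visits $U$ and makes its last such visit by time $T$. By (1), for $U\subseteq Y$,
$$\theta(U)\ge\sum_zg(z)e_U(z)\ge\lambda\,\mathrm{cap}(U)/n.\tag{5}$$

**Step 3: grow the core.**

Reveal the first family one trace at a time. Let $U$ be the union of the sets $P\cap Y$ revealed so far.

Suppose $\theta(U)\le\delta/64$. By (3), the untruncated killed walk from $\sigma$ hits $U$ with probability at most $\delta/32$. By the strong Markov property, it visits $\{z:q_U(z)>1/4\}$ with probability at most $\delta/8$.

Combine this with (4). With probability at least $\delta/4$, the next set $A=P\cap Y$ has $\mathrm{cap}(A)\ge a/2$ and satisfies $q_U\le1/4$ on $A$. In that case, expand $\langle f,Mf\rangle\ge0$ for $f=q_{U\cup A}-q_U-q_A$ to get
$$\mathrm{cap}(U\cup A)\ge\mathrm{cap}(U)+\mathrm{cap}(A)-2\langle q_U,e_A\rangle\ge\mathrm{cap}(U)+a/4 .$$

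Call a round *successful* if $\theta(U)>\delta/64$ already holds or the capacity grows by at least $a/4$. Each round is successful with conditional probability at least $\delta/4$. So, except with probability $e^{-\delta r/32}\le\delta/4$, at least $\delta r/8$ rounds are successful. By (5), the final set $U$ then satisfies
$$\theta(U)\ge\min\Big\{\frac\delta{64},\ \frac{\delta^2a^2r}{2048\,d^2n}\Big\}.$$

The second family misses $U$ with probability at most $e^{-r\theta(U)}$. Since $ar\ge D\sqrt n/\mathrm{poly}(d/\varepsilon)$, this is at most $\delta/4$ when $D$ is large enough. ∎

Call $u$ *typical* if
$$\mu_u\{x:(u,x)\text{ is light and $x$ is not spread}\}\le1/4 .$$
By the symmetry of $\mu$, the sum of the left side over all $u$ is at most $\delta n$. So at most $4\delta n$ vertices are not typical.

**Lemma 11.** If $u$ is typical and $\mathrm{TV}(\mu_u,\mu_v)\le1/2$, then step 3 discards $uv$ with probability at least $1-\delta$.

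*Proof.* Attach imaginary killing coins to the algorithm's walks. Let $\mu'_u(x)$ be the probability that a walk from $u$ dies at $x$ within $T$ steps, and define $\mu'_v$ likewise. By (3), the measure $\nu=\min(\mu'_u,\mu'_v)$ has mass at least $0.45$. Since $u$ is typical, one of two cases holds.

*Case 1: $\nu$ gives mass at least $1/10$ to $\{x:\mu_u(x)>n^{-1/2}\}$.* This set has at most $\sqrt n$ elements. Lemma 5 applies because $R\ge Cn^{1/4}\ln n$.

*Case 2: $\nu$ gives mass at least $1/10$ to the spread vertices.* Let $\sigma$ be the normalised restriction of $\nu$ to them. If a walk from $u$ dies at $x$ within $T$ steps, accept it with probability $\sigma(x)/(10\mu'_u(x))\le1$. Do the same for walks from $v$, using $\mu'_v$.

Each walk is accepted with probability $1/10$. Given acceptance, its place of death has law $\sigma$. Its continuation, with fresh killing coins, therefore yields a $\sigma$-trace contained in the algorithm's $2T$ steps. Except with probability $e^{-\Omega(R)}$, each side has at least $r$ accepted walks. Apply Lemma 10. ∎

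We can now count the kept edges outside $F_k$. With high probability, each of the following four groups has at most $\varepsilon n/4$ edges.

1. The edges of $S$, by the Chernoff bound.
2. The edges reaching step 3 with $\mathrm{TV}(\mu_u,\mu_v)>1/2$. Here we apply Corollary 9 to the components with at least $k$ vertices, using Lemma 6.
3. The edges touching a vertex that is not typical, since $4\delta dn=\varepsilon n/4$.
4. The other kept edges. Given $H$, each candidate is kept independently with probability at most $\delta$, so the Chernoff bound applies.

Since $|F_k|\le n-c$, Theorem 1 follows. ∎

**Corollary 12.** In graphs of maximum degree at most $d$, cycle-freeness can be tested with one-sided error using $\sqrt n\cdot\mathrm{poly}(d/\varepsilon)$ probes.

*Proof.* Run the algorithm with parameter $\varepsilon/4$ on $O(1/\varepsilon)$ random adjacency-list positions, and reject if an edge is discarded. No edge of a forest is ever discarded. If more than $\varepsilon dn/2$ deletions are needed to make $G$ acyclic, then with high probability at least $\varepsilon dn/4$ edges are discarded. The sample then finds one with probability at least $2/3$. ∎

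This matches the $\Omega(\sqrt n)$ lower bound of [GR2] and removes the logarithmic factors from the tester of Czumaj et al. [CGRSSS]. That tester reduces to bipartiteness testing, for which [FR] gives $O(\sqrt n\log n)$.

## 6. Proof of Theorem 3

Let $G$ be connected, with at most $dn/2$ edges. Set
$$k=\lceil C\varepsilon^{-1}\ln^2n\rceil,\quad \ell=\lceil Ck\ln n\rceil,\quad J=\lfloor\log_2d\rfloor,\quad A_j=\{x:\deg x\ge2^j\}\quad(0\le j\le J).$$
In this section, $\tilde O$ also hides powers of $1/\varepsilon$.

A walk whose outcome has class $j$ will cost $\tilde O(2^j)$ probes. To compensate, we map such outcomes to only $\tilde O(n/2^j)$ hubs, so that fewer walks are needed.

### The forest

Give each vertex an independent uniform rank in $[0,1]$. A *centre* is a vertex of rank at most $1/(2k)$. By the Chernoff and union bounds, the following hold with high probability.

- There are at most $n/k$ centres.
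- The first $\ell$ vertices of the breadth-first search from each vertex include a centre.
- For every $j$ and every $x\in A_j$, one of the first $2^j$ neighbours of $x$ has rank at most $4\cdot2^{-j}\ln n$.
- For every $j$, only $O(2^{-j}n\ln n)$ vertices have rank that small.

We use anchor paths as in [PW]. A non-centre searches breadth-first until it has seen $\ell$ vertices. If it finds a centre, its *parent* is the next vertex on its search path to the first centre found.

A parent is strictly closer to the set of centres, so the parent edges form a forest $F$. With high probability, $F$ has at most $n/k$ trees. A search reads at most $\ell$ entries of each of at most $\ell$ lists. So membership in $F$ costs $O(\ell^2)$ probes, whatever the degrees are.

### Hubs

Let $x\in A_j$. If $2^j<\ell$, or if $x$ is a non-centre without a parent, put $\mathrm{hub}_j(x)=x$.

Otherwise $\deg x\ge\ell$, so $x$ or its parent is a centre $c$. Define the *$j$-leader* of $x$ to be $c$ if $c\in A_j$. If $c\notin A_j$, it is the first child of $c$, in adjacency-list order, that lies in $A_j$. Let $\mathrm{hub}_j(x)$ be the vertex of least rank among the first $2^j$ neighbours of the leader. Call the edge from the leader to the hub a *link*.

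This construction has four properties.

- The vertex $x$ is joined to $\mathrm{hub}_j(x)$ by edges of $F$ and links.
- Computing $\mathrm{hub}_j(x)$ costs $\tilde O(2^j)$ probes, since we look for children of $c$ only when $\deg c<2^j$.
- A $j$-leader is its own $j$-leader. So we can recognise a link with $\tilde O(d)$ probes, by examining both endpoints for every $j$.
- With high probability, there are at most $(J+1)n/k$ links, and $\mathrm{hub}_j$ takes $O(\ell n/2^j)$ values.

### The algorithm

Put $I=\lceil\log_2(4d/\varepsilon)\rceil$. Form $E=E_0\supseteq E_1\supseteq\dots\supseteq E_I$ by retaining each edge independently with probability $1/2$ at each stage. Use the killing weights
$$\kappa_x=\kappa\max\{1,\deg(x)/d\},\qquad \kappa=\frac1{2^{13}k^3(J+1)\ln(n+1)} .$$
Then $\kappa(V)\le2\kappa n$.

Keep $F$, the links and $E_I$. Any other edge $uv$ lies in $E_{i-1}\setminus E_i$ for some $i$. For each $j=0,\dots,J$, run
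$$R_j=\big\lceil C(J+1)\sqrt{\ell n/2^j}\,\ln n\big\rceil$$
killed $(F\cup E_i)$-walks from each of $u$ and $v$. Abandon a walk if it exceeds $T_j=\lceil2^{j+2}\kappa^{-1}\ln n\rceil$ steps. A completed walk whose outcome $x$ has class $j$ reports $\mathrm{hub}_j(x)$. Discard $uv$ if and only if the two sides report a common vertex.

**Connectivity.** The endpoints of a discarded edge of $E_{i-1}\setminus E_i$ are joined by edges of $F$, links and edges of $E_i$. By downward induction on $i$, the endpoints of every edge are connected in $K$.

**Probes.** The cost is
$$\tilde O(d)+\sum_{j\le J}R_j\cdot\tilde O(2^j)=\tilde O(\sqrt{dn}).$$

**Size.** For each $i$, condition on the ranks and on $E_{i-1}$. Apply Corollary 9 with $E'=E_{i-1}$, $S=E_i$ and $p=1/2$. Over all levels, with high probability only $O(In\ln(dk)/k)\le\varepsilon n/4$ tested edges have $\mathrm{TV}(\mu_u,\mu_v)>1/2$.

Consider any other tested edge. The measure $\min(\mu_u,\mu_v)$ gives mass at least $1/(2J+2)$ to some class $j$. A walk with outcome in class $j$ visits only vertices of class at most $j$. At such a vertex $x$, the probability of death is
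$$\frac{\kappa}{\kappa+\min(\deg x,d)}\ge\kappa2^{-j-2}.$$
So the probability that a walk has its outcome in class $j$ and exceeds $T_j$ steps is at most $1/n$.

The two laws of the reports for this $j$ therefore dominate a common measure of mass at least $1/(4J+4)$, supported on $O(\ell n/2^j)$ hubs. By Lemma 5, the edge is discarded with probability at least $1-n^{-5}$.

Finally, with high probability there are at most $\varepsilon n/4$ links and $|E_I|\le\varepsilon n/4$. Hence $|K|\le(1+\varepsilon)n$. ∎

## 7. Proof of Theorem 4

As in [LRR], we hide a small cut at the queried edge. We also hide the informative edges among many clique edges.

**The base graph.** Its vertex set is $[N]\times\mathbb Z_b$, and each cluster $\{i\}\times\mathbb Z_b$ is a clique. For each $(a,s)\in\mathbb Z_b\times[40]$, choose an independent uniformly random $N$-cycle $\pi_{a,s}$ on $[N]$. Add the *cross edges*
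$$\{(i,a),\ (\pi_{a,s}(i),a+s)\},\qquad i\in[N].$$
Since $b\ge81$, the graph is simple. It is $d$-regular, with $80$ cross edges at each vertex and $40bN=20n$ cross edges in total. Order each adjacency list independently and uniformly at random.

Let $B$ be the multigraph obtained by contracting the clusters. It is a union of Hamilton cycles, so it stays connected when any one edge is deleted.

**The input graph.** Give each cross edge a sign in $\mathbb Z_2$, and give clique edges sign $0$. Replace each vertex $x$ by $(x,0)$ and $(x,1)$, both inheriting its list order. Replace an edge $xy$ of sign $t$ by the two edges $\{(x,z),(y,z+t)\}$, for $z\in\mathbb Z_2$.

This graph is $d$-regular on $n$ vertices. It is disconnected exactly when there is a map $\tau:[N]\to\mathbb Z_2$ such that every edge $ij$ of $B$ has sign $\tau(i)+\tau(j)$.

Choose a uniformly random cross edge $e$ and query both of its copies. Let $\mathcal D$ be the event that both are discarded. Consider two experiments.

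- **I.** All cross-edge signs are independent and uniform. The input is connected with probability at least $1-2^{N-40bN}$. An output with at most $2n$ edges retains a copy of at most one tenth of the cross edges. Hence $\Pr_{\rm I}[\mathcal D]>0.59$.
- **II.** Choose $\tau$ uniformly, give each edge $ij$ of $B$ the sign $\tau(i)+\tau(j)$, and flip the sign of $e$. The input is connected, and the two copies of $e$ form a cut. Hence $\Pr_{\rm II}[\mathcal D]\le1/3$.

We may let the algorithm probe the signed base graph directly, without repeating a probe. Call a cross edge *seen* if it is $e$ or was returned by a probe.

Fix the base graph, its list orders, $e$ and the tape. In both experiments, the signs on any forest of $B$ are independent and uniform. So each transcript whose seen edges form a forest has the same probability in both. It follows that
$$\Pr\nolimits_{\rm I}[\text{the seen edges contain a cycle of }B]\ge0.59-1/3>1/4.\tag{6}$$

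Now work in experiment I, and suppose the two queries make at most $q$ probes in total. While fewer than $d/2$ entries of a list have been read, a new probe to it returns a cross edge with probability at most $160/d$. At most $2q/d$ lists are read further, and each contains $80$ cross edges. So the expected number of probes returning cross edges is at most $320q/d$.

Put $r=\sqrt N/20$, and suppose $q\le10^{-6}d\sqrt N$. By Markov's inequality, more than $r$ probes return cross edges with probability less than $0.01$.

Consider the $t$-th newly seen cross edge, where $t\le r$. The $t$ edges seen before it touch at most $2r$ clusters. Given the history, its permutation is uniform among the $N$-cycles containing the arcs already seen. Its far endpoint is therefore uniform over at least $N-r-1\ge N/2$ clusters. So it closes a cycle with probability at most $4r/N$.

The probability of seeing a cycle is thus at most $0.01+4r^2/N=0.02$, contradicting (6). Hence $q>10^{-6}d\sqrt N\ge10^{-6}\sqrt{dn/2}$. ∎
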